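# SELMER MODULES OVER DIVISION FIELDS; THE CASE OF THE CURVE $X_1(11)$

Claude

*Autonomous unpublished manuscript*

Let $E$ be an elliptic curve without complex multiplication over a number field $F$, with good ordinary reduction above a prime $p\ge5$. Put $F_\infty=F(E[p^\infty])$, suppose that $G=\mathrm{Gal}(F_\infty/F)$ is pro-$p$, and let $H$ be the subgroup fixing $\mu_{p^\infty}$. The dual $X$ of the $p^\infty$-Selmer group of $E$ over $F_\infty$ is a module over the noncommutative Iwasawa algebra $\Lambda(G)$. A torsion module over this ring can be *completely faithful*: even up to pseudo-isomorphism, none of its nontrivial subquotients has a nonzero annihilator. Coates, Schneider and Sujatha asked whether $X$ has this property when it is finitely generated over $\Lambda(H)$ ([5]; see also [17]). The basic example of the theory is $E=X_1(11)$, $p=5$, $F=\mathbb Q(\mu_5)$, where $X$ has rank $4$ over $\Lambda(H)$ ([4]).

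We answer the question for this curve: $X$ is completely faithful, and it is even simple modulo pseudo-null modules (Theorem 4.1.1). Completely faithful Selmer modules were found over Kummer towers by Hachimori and Venjakob [12]. Backhausz and Zábrádi [2] found them over the division tower of a *second* curve, using a criterion of Ardakov [1]. Their method requires rank $1$ over $\Lambda(H)$, and they point out that this excludes the tower of $E$ itself. I know of no earlier example over that tower.

We also prove, for the same curve and tower, Conjecture B of Coates and Sujatha [6]: the dual fine Selmer group is pseudo-null (Theorem 4.2.1). We then prove it over the $3$-power division tower of infinitely many curves without complex multiplication over $\mathbb Q(\mu_3)$ (Theorem 5.2.1). For earlier cases of this conjecture, see [18] and [15]. For an arbitrary curve, neither question is settled here.

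The proof for $X_1(11)$ has three steps. First, the centre of $G$ acts through a $4\times4$ matrix over $\Lambda(H)$, whose linear term is a cup product, as in the work of McCallum and Sharifi [20]. This term is diagonalizable, so it cannot give simplicity. Second, we reach the next term by twisting by a character of conductor $275$. The functional equation reduces that term to one constant, and a Bernoulli number shows that the constant is nonzero. Third, we take symbols, as in [5], but for a weighted filtration in which the two terms have the same degree.

## Contents

1. Preliminaries on Iwasawa algebras
2. Cohomology of the division tower
3. The Selmer module of $X_1(11)$
4. Consequences
5. The Hesse pencil

## 1. Preliminaries on Iwasawa algebras

**1.1. Notation.** Let $p$ be odd, $G=1+pM_2(\mathbb Z_p)$ and $H=G\cap SL_2(\mathbb Z_p)$. Then $G=H\times C$, where $C$ is generated by the scalar $z=1+p$. We write $\Lambda(\cdot)=\mathbb Z_p[[\cdot]]$, $\Omega(\cdot)=\mathbb F_p[[\cdot]]$ and $\overline M=M/pM$.

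The groups $G$ and $H$ are uniform, so their Iwasawa algebras are noetherian domains. The graded rings of $\Omega(G)$ and $\Omega(H)$ for their maximal ideals $\mathfrak m_G$ and $\mathfrak m_H$ are polynomial rings in $4$ and $3$ variables ([7, Ch. 7]). Modules are left modules, and matrices act on the right of row vectors. Ranks are taken over the skew field of fractions.

We use three known facts.

- A $\Lambda(G)$-module that is finitely generated over $\Lambda(H)$ is pseudo-null if and only if its $\Lambda(H)$-rank is $0$ ([24]).
- If $M$ is finitely generated over $\Lambda(H)$, then $\operatorname{rank}_{\Lambda(H)}M\le\operatorname{rank}_{\Omega(H)}\overline M$ ([13]).
- Let $p\ge5$, and let $M$ be a finitely generated torsion $\Lambda(G)$-module without nonzero pseudo-null submodules. Then $M$ is completely faithful if and only if it is torsion-free over $\Lambda(C)$ (Ardakov [1]).

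Here $M$ is called completely faithful if $\operatorname{Ann}N=0$ whenever $N$ is isomorphic, in the quotient category by pseudo-null modules, to a nonzero subquotient of $M$.

**1.2. A weighted filtration.** Suppose $p\ge5$. The group $H$ is topologically generated by
$$h=\begin{pmatrix}(1+p)^{-1}&0\\0&1+p\end{pmatrix},\qquad n=\begin{pmatrix}1&0\\p&1\end{pmatrix},\qquad n'=\begin{pmatrix}1&p\\0&1\end{pmatrix}.$$
Give $s=h-1$ the weight $1$, and give $y=n-1$ and $y'=n'-1$ the weight $2$. Let $J_k\subset\Omega(H)$ be the closed span of the words in $s,y,y'$ of weight at least $k$. Then $J_kJ_l\subset J_{k+l}$ and $\mathfrak m_H^k\subset J_k\subset\mathfrak m_H^{\lceil k/2\rceil}$.

**1.2.1. Lemma.** *The graded ring of this filtration is the polynomial ring $R=\mathbb F_p[s,y,y']$. If $x\in J_k$, then $xh-hx\in J_{k+3}$.*

*Proof.* Commutators in $H$ are $p$-th powers. Hence the ring commutator of two of $s,y,y'$ lies in $\mathfrak m_H^p\subset J_5$. The second assertion follows by the Leibniz rule. Also, the graded ring is commutative, hence a quotient of $R$. For a proper quotient we would have $\dim\Omega(H)/J_k=O(k^2)$, which contradicts $J_k\subset\mathfrak m_H^{\lceil k/2\rceil}$. □

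**1.2.2. Proposition.** *Let $A\in M_m(\Lambda(H))$. Suppose that $\overline A-hI$ has entries in $J_2$, and let $B\in M_m(R)$ be its class modulo $J_3$. Suppose that the characteristic polynomial of $B$ is irreducible over $\operatorname{Frac}R$. Then every nonzero $A$-stable submodule of $\Lambda(H)^m$, or of $\Omega(H)^m$, has rank $m$.*

*Proof.* Let $N$ be such a submodule of rank less than $m$. Choose a nonzero $x\in N$ and a nonzero column $f$ with $Nf=0$. The operator $\Phi(x)=xA-hx$ preserves $N$, so
$$\Phi^i(x)f=0\qquad(i\ge0).$$
Over $\Lambda(H)$, divide $x$ and $f$ by the largest possible powers of $p$ and reduce modulo $p$. These identities persist, so we may assume that we are over $\Omega(H)$.

Let $\hat x$ and $\hat f$ be the leading forms of $x$ and $f$, with $\hat x$ of degree $k$. By Lemma 1.2.1, $\Phi^i(x)$ has entries in $J_{k+2i}$, and its class in that degree is $\hat xB^i$. Therefore $\hat xB^i\hat f=0$ for all $i$. The vectors $\hat xB^i$ thus span a nonzero proper $B$-stable subspace of $(\operatorname{Frac}R)^m$, which is impossible. □

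**1.3. Linear terms.** Let $D$ be a matrix with entries in $\mathfrak m_G$. An element $\xi$ of the four-dimensional space
$$\mathrm{Hom}(G,\overline{\mathbb F}_p)=\mathrm{Hom}(\mathfrak m_G/\mathfrak m_G^2,\overline{\mathbb F}_p)$$
can be applied to the entries of $D$. Call the result $D(\xi)$. Let $\tau(g)=\operatorname{tr}((g-1)/p)\bmod p$. This homomorphism is trivial on $H$.

**1.3.1. Lemma.** *Suppose that $D(\tau)$ is surjective, and that the set of $\xi$ for which $D(\xi)$ is not surjective has dimension at most $2$. Then $N=\operatorname{coker}D$ is a finitely generated torsion $\Omega(H)$-module.*

*Proof.* Modulo $\mathfrak m_H$, the matrix $D$ is $z-1$ times a surjective matrix over $\mathbb F_p[[z-1]]$. So $(z-1)N\subset\mathfrak m_HN$. Hence $N$ is finitely generated over $\Omega(H)$, and $\mathfrak m_G^kN=\mathfrak m_H^kN$.

The graded module of $N$ is a quotient of the cokernel of the linear part of $D$, whose support has dimension at most $2$. Thus $\dim N/\mathfrak m_H^kN=O(k^2)$. If $N$ had positive rank, it would surject onto a nonzero left ideal $\mathfrak a$ of $\Omega(H)$. But $\dim\mathfrak a/(\mathfrak a\cap\mathfrak m_H^k)$ grows like $k^3$. □

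## 2. Cohomology of the division tower

**2.1. Notation.** Let $p$ be odd, and let $E_0$ be an elliptic curve over a number field $F$ such that $V=E_0[p]$ is rational over $F$. Let $E$ be isogenous to $E_0$ over $F$, and put $T=T_pE$ and $F_\infty=F(E[p^\infty])$. Let $S$ be the set of primes dividing $p$ or the conductor. Let $\mathcal G$ be the Galois group of the maximal extension of $F$ unramified outside $S$. Over $F$ we identify $\mu_p$ with $\mathbb F_p$.

The action on $T_pE_0$ embeds $\mathrm{Gal}(F_\infty/F)$ in $G$, and $g\mapsto(g-1)/p$ identifies $G/G^p$ with $\mathrm{End}(V)$. At a prime $v\nmid p$ of split multiplicative reduction, let $\ell_v\subset V$ be the line $\mu_p$ of the Tate parametrization.

**2.1.1. Lemma.** *Let $v$ be such a prime, with $v(j(E_0))=-p$ and $Nv\not\equiv1\bmod p^2$. The image of its decomposition group in $\mathrm{End}(V)$ is $\mathrm{Hom}(V,\ell_v)$, and the dual of this space is $H^1(F_v,\mathbb F_p)$. If two such primes have distinct lines, then $\mathrm{Gal}(F_\infty/F)=G$.*

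*Proof.* In a Tate basis, the decomposition group acts by matrices $\left(\begin{smallmatrix}*&*\\0&1\end{smallmatrix}\right)$. On Frobenius the first entry is $Nv$. A generator of tame inertia acts unipotently, with upper right entry of valuation $1$. This gives the image. The second assertion holds because $H^1(F_v,\mathbb F_p)$ has dimension $2$. Finally, two such images span the Frattini quotient $\mathrm{End}(V)$. □

From now on we assume that $\mathrm{Gal}(F_\infty/F)=G$.

**2.2. Minimal complexes.** Galois groups act on $\Lambda(G)$ by right multiplication by the inverse. For a Galois lattice $W$, the complex $R\Gamma(\mathcal G,W\otimes\Lambda(G))$ is perfect, and its formation commutes with derived change of coefficients. The same holds for local cohomology ([9, §1.6]), hence for cones of localization maps.

Such a complex $P$ has a minimal free model, whose rank in degree $i$ is $\dim H^i(\mathbb F_p\otimes^LP)$. Modulo $p$ and $\mathfrak m_G^2$, its differential is the connecting map for
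$$0\to\mathfrak m_G/\mathfrak m_G^2\to\Omega(G)/\mathfrak m_G^2\to\mathbb F_p\to0.$$
In Galois cohomology, the value of this connecting map at $\xi$ is, up to sign, the cup product with $\xi$.

**2.3. Fine Selmer groups.** Let $Y$ be the dual of the fine Selmer group of $E$ over $F_\infty$, that is, of the group of everywhere locally trivial classes in $H^1(F_\infty,E[p^\infty])$. Let $X'$ be the Galois group of the maximal unramified abelian pro-$p$ extension of $F_\infty$ in which the primes above $p$ split completely. Put $N=H^2(\mathcal G,\Omega(G))$.

If $\mathcal G$ acts on $W$ through $G$, the map $w\otimes g\mapsto gw\otimes g$ gives
$$H^2(\mathcal G,W\otimes\Omega(G))\cong\overline W\otimes N,\tag{2.3.1}$$
with the diagonal action on the right. As $G$ is pro-$p$, this module is a successive extension of $\dim\overline W$ copies of $N$.

**2.3.1. Lemma.** *If $N$ is finitely generated and torsion over $\Omega(H)$, then $Y$ and $X'$ are pseudo-null.*

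*Proof.* By Poitou–Tate duality, $Y$ and $X'$ embed in $H^2(\mathcal G,W\otimes\Lambda(G))$, for $W=T$ and $W=\mathbb Z_p(1)$ respectively. Since $\mathrm{cd}_p\,\mathcal G\le2$, the reduction of this module modulo $p$ is (2.3.1). Apply Nakayama's lemma and the first two facts of §1.1. □

## 3. The Selmer module of $X_1(11)$

**3.1. The Galois group.** Let $p=5$ and $F=\mathbb Q(\mu_5)$. Let $\mathfrak p$ be the prime above $5$, and $\omega$ the Teichmüller character. We use the following standard facts on the curves of conductor $11$ (see [8]).

- For $E_0=X_0(11)$ we have $E_0[5]\cong\mathbb Z/5\oplus\mu_5$, and $E=X_1(11)$ is $E_0/\mu_5$.
- The minimal discriminant of $E_0$ is $-11^5$. That of its quotient by either summand is $-11$.
- The reduction is split multiplicative at $11$ and good ordinary at $5$. The trace of Frobenius at $2$ is $-2$.

Lift $\mathrm{Gal}(F/\mathbb Q)$ to a subgroup $\Delta$ of an inertia group at $5$ in $\widetilde G=\mathrm{Gal}(F_\infty/\mathbb Q)$. Choose a basis $e_1,e_2$ of $T_5E_0$ in which $\Delta$ acts by $\operatorname{diag}(1,\omega)$. Then $T=\langle e_1,e_2/5\rangle$, and the ordinary line $T^+\subset T$ at the chosen place is spanned by $e_2/5$. Put $T^-=T/T^+$.

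Define $a,b,c,d\in H^1(\mathcal G,\mathbb F_5)$ by
$$g\equiv1+5\begin{pmatrix}a(g)&b(g)\\c(g)&d(g)\end{pmatrix}\pmod{25}\quad\text{on }T_5E_0.$$
The class $b$ is trivial at $\mathfrak p$, and $a$ is unramified there. There is an exact sequence of Galois modules over $\mathbb Q$,
$$0\to\mathbb F_5e_1\to\overline T\to\mu_5\to0,\tag{3.1.1}$$
whose class over $F$ is $b$. The line $\mathbb F_5e_1$ maps isomorphically onto $\overline{T^-}$.

For $v\mid11$, the discriminant of $E_0/\ell_v$ has valuation $25$, so $\ell_v$ is neither coordinate axis. As $\Delta$ permutes the four primes above $11$, we can label them $v_t$, for $t\in\mathbb F_5^\times$, so that $\ell_{v_t}=\langle e_1+te_2\rangle$. Lemma 2.1.1 gives $\widetilde G=G\rtimes\Delta$, a result of Lang and Trotter [16]. It also gives
$$c=ta\ \text{ and }\ d=tb\ \text{ at }v_t,\qquad a,b\ \text{ is a basis of }H^1(F_{v_t},\mathbb F_5).\tag{3.1.2}$$
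The local cup product is alternating and nondegenerate, so $a\cup b\ne0$ at $v_t$.

**3.2. The Selmer complex.** Write $H^i=H^i(\mathcal G,\mathbb F_5)$. As $F$ has class number one, $H^1=\mathcal O_F[1/55]^\times\otimes\mathbb F_5$ has dimension $7$. Also $H^2$ is the group of families of local invariants on $S$ with sum zero. In particular $H^2\cong\bigoplus_{v\mid11}H^2(F_v,\mathbb F_5)$.

**3.2.1. Lemma.** *The map $H^1\to\bigoplus_{v\mid11}H^1(F_v,\mathbb F_5)$ is injective, and its image is the orthogonal complement of $(b_v)_v$. The map $H^1\to H^1(F_{\mathfrak p},\mathbb F_5)$ is surjective, with kernel $\mathbb F_5b$.*

*Proof.* The first kernel is a $\Delta$-stable subspace of $\mathcal O_F[1/5]^\times\otimes\mathbb F_5$. This space has the basis $5$, $\zeta_5$, $(1+\sqrt5)/2$, whose elements lie in three distinct eigenspaces. None of them is a fifth power modulo a prime above $11$, since the fifth powers in $\mathbb F_{11}^\times$ are $\pm1$. This proves injectivity. The image is then a hyperplane. It is orthogonal to $(b_v)_v\neq0$ by reciprocity, because $b_{\mathfrak p}=0$.

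Suppose that $x\in H^1(F_{\mathfrak p},\mathbb F_5)$ is orthogonal to $H^1$. By Poitou–Tate duality, $x$ comes from a global class that is trivial above $11$. So $x=0$, and the second map is surjective. Its target has dimension $6$, so its kernel is $\mathbb F_5b$. □

For a compact $\mathcal G$-module $M$, put
$$\widetilde{R\Gamma}(F,M)=\operatorname{Cone}\bigl(R\Gamma(\mathcal G,T\otimes M)\to R\Gamma(F_{\mathfrak p},T^-\otimes M)\bigr)[-1],$$
with cohomology $\widetilde H^i(F,M)$. No condition is imposed at $11$. We define $\widetilde{R\Gamma}(\mathbb Q,M)$ in the same way.

**3.2.2. Lemma.** *We have $\widetilde H^i(F,\mathbb F_5)=0$ for $i\ne1,2$. The map $\overline T\to\mu_5$ induces isomorphisms*
$$\widetilde H^1(F,\mathbb F_5)\cong\{u\in H^1:b\cup u=0\}\cong\bigoplus_{v\mid11}\mathbb F_5b_v,\qquad\widetilde H^2(F,\mathbb F_5)\cong H^2.$$

*Proof.* By (3.1.1) there is a triangle $P\to\widetilde{R\Gamma}(F,\mathbb F_5)\to R\Gamma(\mathcal G,\mathbb F_5)$, where
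$$P=\operatorname{Cone}\bigl(R\Gamma(\mathcal G,\mathbb F_5)\to R\Gamma(F_{\mathfrak p},\mathbb F_5)\bigr)[-1].$$
By Lemma 3.2.1, the only nonzero cohomology groups of $P$ are $H^1(P)=\mathbb F_5b$ and $H^2(P)=\ker(H^2\to H^2(F_{\mathfrak p},\mathbb F_5))$. The latter has dimension $3$.

The connecting maps are cup products with $b$, up to sign. The map $H^0\to H^1(P)$ is bijective. The kernel of $H^1\to H^2(P)$ consists of the $u$ with $u_v\in\mathbb F_5b_v$ for all $v\mid11$. By Lemma 3.2.1 it is $\bigoplus\mathbb F_5b_v$, of dimension $4$. So this second map has rank $3$ and is surjective. □

Put $\mathcal X=\widetilde H^2(F,\Lambda(G))$. By Shapiro's lemma it equals $\widetilde H^2(\mathbb Q,\Lambda(\widetilde G))$, so $\Delta$ acts on it.

**3.2.3. Proposition.** *(1) The complex $\widetilde{R\Gamma}(F,\Lambda(G))$ has cohomology only in degree $2$, and $\mathcal X$ is free of rank $4$ over $\Lambda(H)$.*

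*(2) In any basis of $\mathcal X$, the matrix $A$ of $z$ satisfies*
$$\overline A\equiv hI+yB_0\pmod{\mathfrak m_H^2},$$
*where $B_0\in M_4(\mathbb F_5)$ has characteristic polynomial $U^4-1$.*

*(3) The dual Selmer group $X$ is a $\Lambda(G)$-submodule of $\mathcal X$ of rank $4$ over $\Lambda(H)$.*

*Proof.* By Lemma 3.2.2, the minimal model is $D:\Lambda(G)^4\to\Lambda(G)^4$, in degrees $1$ and $2$. Let $u_t$ and $w_t$ be the classes of degrees $1$ and $2$ whose components at $v_t$ are $b$ and $a\cup b$, and whose other components above $11$ vanish. For $\xi=\alpha a+\beta b+\gamma c+\delta d$, formula (3.1.2) gives
$$\xi\cup u_t=(\alpha+t\gamma)w_t.$$
The isomorphisms of Lemma 3.2.2 commute with the connecting maps of §2.2. Moreover $\xi(z)=\alpha+\delta$, $\xi(h)=\delta-\alpha$ and $\xi(n)=\gamma$. Therefore
$$\overline D\equiv\pm\tfrac12\operatorname{diag}(z-h+2ty)_{t\in\mathbb F_5^\times}\pmod{\mathfrak m_G^2}.\tag{3.2.1}$$

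Modulo the maximal ideal of $\Lambda(H)$, the matrix $D$ is thus $z-1$ times an invertible matrix. Consider the map
$$\Lambda(G)^4\oplus\Lambda(H)^4\to\Lambda(G)^4,\qquad(x,x')\mapsto xD+x'.$$
It is a map of topologically free compact $\Lambda(H)$-modules, bijective modulo the maximal ideal. So it is bijective, which proves (1).

We also get $(z-1)\overline{\mathcal X}\subset\mathfrak m_H\overline{\mathcal X}$, hence $\mathfrak m_G^2\overline{\mathcal X}=\mathfrak m_H^2\overline{\mathcal X}$. Now (3.2.1) gives (2) with $B_0=\operatorname{diag}(-2t)$. Since $\overline A\equiv I\bmod\mathfrak m_H$, a change of basis only conjugates $B_0$.

For (3), apply Poitou–Tate duality at each finite layer and pass to the limit. We obtain an exact sequence
$$0\to X\to\mathcal X\to\bigoplus_{v\in S}\Lambda(G)\otimes_{\Lambda(G_v)}W_v.$$
Here $G_v$ is a decomposition group. The module $W_v$ is the Pontryagin dual of $E[5^\infty]$ if $v\mid11$, and of $T^-\otimes\mathbb Q_5/\mathbb Z_5$ if $v=\mathfrak p$. We have used that, over $F_\infty$, the Kummer condition is zero above $11$ and is the image of the cohomology of $T^+\otimes\mathbb Q_5/\mathbb Z_5$ above $5$ ([3]).

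For each $v\in S$ we have $G=HG_v$, and $H\cap G_v$ is infinite. Indeed, above $11$ it contains inertia. At $\mathfrak p$, the cyclotomic tower is totally ramified, while the unramified character on $T^-$ has infinite order. The last term of the sequence is therefore $\Lambda(H)$-torsion. □

**3.3. The weighted symbol.** By Lemma 3.2.2, $\overline{\mathcal X}/\mathfrak m_H\overline{\mathcal X}\cong\bigoplus_{v\mid11}H^2(F_v,\mu_5)$ is the regular representation of $\Delta$. So $\mathcal X$ has a basis $(x_j)_{j\in\mathbb Z/4}$ over $\Lambda(H)$ such that $\Delta$ acts on $x_j$ by $\omega^j$. We fix such a basis.

As $z$ commutes with $\Delta$, conjugation by $\Delta$ multiplies the entry $A_{jk}$ by $\omega^{j-k}$. It multiplies the basis $s^2,y,y'$ of $J_2/J_3$ by $1,\omega,\omega^{-1}$. The image of $\mathfrak m_H^2$ in $J_2/J_3$ is spanned by $s^2$. By Proposition 3.2.3, $\overline A-hI$ therefore has entries in $J_2$, and its class modulo $J_3$ is
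$$B=yB_0+s^2\operatorname{diag}(r_0,r_1,r_2,r_3),\qquad r_j\in\mathbb F_5.$$
The only nonzero entries of $B_0$ are in the positions $(j,j-1)$. Hence
$$\det(U-B)=\prod_j(U-r_js^2)-y^4.\tag{3.3.1}$$

**3.4. Twists and functional equation.** Let $\zeta$ be a primitive fifth root of unity, $\mathcal O=\mathbb Z_5[\zeta]$ and $\pi=\zeta-1$. The homomorphisms $a$ and $d$ are $\Delta$-invariant, and we extend them to $\widetilde G$ by zero on $\Delta$. Put $\chi=\zeta^d$. Then $\chi(h)=\chi(z)=\zeta$ and $\chi(n)=\chi(n')=1$.

**3.4.1. Lemma.** *Let $\operatorname{ind}$ be the discrete logarithm to the base $2$ modulo $11$. As a Dirichlet character, $\chi$ has conductor $275$, and*
$$\chi^{-1}(m)=\zeta^{e(m)},\qquad e(m)=\frac{m^4-1}5+\operatorname{ind}m\pmod 5.$$

*Proof.* The determinant gives $m\equiv\omega(m)(1+5a(m)+5d(m))\bmod25$. So $a+d=-(m^4-1)/5$. The character $a$ is unramified outside $11$, so it is a multiple of $\operatorname{ind}$. The trace of Frobenius at $2$ gives
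$$-2\equiv(1+5a(2))+2(1-5a(2))\pmod{25},$$
whence $a(2)=1$. □

We have $\widetilde G=(H\rtimes\Delta)\times C$. For $\lambda\in1+\pi\mathcal O$, let $\eta_{j,\lambda}$ be the character equal to $\omega^j\chi$ on $H\rtimes\Delta$ and sending $z$ to $\lambda$.

The module $\mathcal X$ is projective over $\Lambda(H\rtimes\Delta)$. Its specialization at $\omega^j\chi$ is $\mathcal Ox_j$, on which $z$ acts by $\lambda_j=\chi(A_{jj})$. The homomorphism $\Omega(H)\to\mathcal O/5$ defined by $\chi$ sends $s$ to $\pi$, kills $y$ and $y'$, and sends $J_3$ into $(\pi^3)$. Therefore
$$\lambda_j\equiv\zeta(1+r_j\pi^2)\pmod{\pi^3}.\tag{3.4.1}$$
By change of coefficients,
$$\widetilde{R\Gamma}\bigl(\mathbb Q,\mathcal O(\eta_{j,\lambda}^{-1})\bigr)\simeq\bigl[\mathcal O\xrightarrow{\lambda-\lambda_j}\mathcal O\bigr]\quad\text{in degrees }1,2.\tag{3.4.2}$$

The next statement comes from the algebraic functional equation (Greenberg [10]). As in Perrin-Riou [22, §3.2], we obtain it from duality for twisted representations.

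**3.4.2. Proposition.** *We have $r_{-j}=-r_j$. In particular $r_0=r_2=0$.*

*Proof.* Let $\eta=\eta_{j,\lambda}$. Inertia at $11$ lies in $H$ and acts unipotently on $T$, while $\eta$ is nontrivial on it. So the local cohomology at $11$ of $T\otimes\mathcal O(\eta^{\pm1})$ vanishes after inverting $5$. At $5$, the line $T^+$ is its own orthogonal complement for the Weil pairing.

By global duality ([21, §6.3]), the Selmer complexes of $\eta$ and $\eta^{-1}$ are then dual up to a shift, after inverting $5$. One is rationally acyclic if and only if the other is.

Let $\sigma$ be the automorphism $\zeta\mapsto\zeta^{-1}$ of $\mathcal O$. It takes $\eta_{j,\lambda}^{-1}$ to $\eta_{-j,\sigma(\lambda)^{-1}}$. So (3.4.2) gives
$$\lambda_{-j}\,\sigma(\lambda_j)=1.$$
As $\sigma(\pi)^2\equiv\pi^2\bmod\pi^3$, the result follows from (3.4.1). □

**3.5. A Bernoulli number.** It remains to decide whether $r_3$ vanishes. We compare an odd twist of $E$ with a Dirichlet $L$-value, following Greenberg and Vatsal [11].

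**3.5.1. Lemma.** *For $\theta=\chi^{-1}$, the Bernoulli number $B_{2,\theta}$ has $\pi$-adic valuation $2$.*

*Proof.* Put $f=275$ and $S_k=\sum_{0<m<f/2}\theta(m)m^k$. As $\theta$ is even and nontrivial, $S_0=0$ and $fB_{2,\theta}=\sum_{0<m<f}\theta(m)m^2$. Group the terms of this sum first in pairs $m,f-m$, then in pairs $2m,f-2m$. This gives
$$fB_{2,\theta}=2S_2-2fS_1=\theta(2)(8S_2-4fS_1).$$
Hence $(\theta(2)^{-1}-4)B_{2,\theta}=4S_1$, and $B_{2,\theta}$ has the same valuation as $S_1$. The integers $m\le137$ prime to $55$ are distributed as follows.

| $e(m)$ | $m$ | sum |
|---|---|---|
| 0 | 1, 28, 31, 32, 41, 42, 43, 48, 63, 71, 72, 73, 76, 91, 104, 108, 113, 114, 119, 136 | 1406 |
| 1 | 14, 16, 21, 24, 36, 38, 52, 54, 57, 68, 78, 81, 92, 101, 102, 106, 116, 117, 122, 137 | 1432 |
| 2 | 7, 8, 12, 18, 19, 26, 27, 34, 39, 46, 51, 53, 58, 61, 69, 79, 87, 97, 109, 127 | 1027 |
| 3 | 4, 6, 9, 13, 17, 23, 29, 74, 83, 89, 94, 98, 103, 107, 111, 112, 118, 124, 128, 134 | 1476 |
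| 4 | 2, 3, 37, 47, 49, 56, 59, 62, 64, 67, 82, 84, 86, 93, 96, 123, 126, 129, 131, 133 | 1529 |

As $5\in\pi^4\mathcal O$, we find
$$S_1\equiv1+2\zeta+2\zeta^2+\zeta^3+4\zeta^4\equiv10+25\pi+29\pi^2\equiv-\pi^2\pmod{\pi^3}.\qquad\square$$

**3.5.2. Proposition.** *We have $r_3\ne0$.*

*Proof.* Take $j=3$ and $\lambda=\zeta$ in (3.4.2), so that $\eta_{j,\lambda}^{-1}=\omega\theta$. With $M=(\mathcal O/5)(\omega\theta)$, we get
$$\widetilde H^2(\mathbb Q,M)\cong\mathcal O/(5,\zeta-\lambda_3).$$
By (3.4.1), it suffices to show that this module has length $2$.

The map $R\Gamma(\mathbb Z[1/55],\mu_5)\to R\Gamma(\mathbb Q_5,\mu_5)$ is a quasi-isomorphism. Indeed, both sides vanish in degree $0$. In degree $1$, the numbers $5$ and $11$ form a basis of $\mathbb Q_5^\times\otimes\mathbb F_5$. In degree $2$, we have $\mathrm{Br}(\mathbb Z[1/55])[5]\cong\mathrm{Br}(\mathbb Q_5)[5]$.

The same then holds for $M$, which is a successive extension of copies of $\mu_5$. So (3.1.1) gives
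$$\widetilde H^2(\mathbb Q,M)\cong H^2(\mathbb Z[1/55],\mu_5\otimes M)=Q/5Q,\qquad Q=H^2(\mathbb Z[1/55],\mathcal O(\theta)(2)).$$

Let $L$ be the real quintic field cut out by $\theta$, and let $k$ be $\mathbb Q$ or $L$. As $\sqrt5\notin k$, we have $H^0(k,\mathbb Q_5/\mathbb Z_5(2))=0$. By the Birch–Tate formula (Mazur–Wiles [19], with [23]), the order of $H^2(\mathcal O_k[1/5],\mathbb Z_5(2))$ is then the $5$-part of $\zeta_k(-1)$. Inverting the unique prime above $11$ multiplies this order by $|\mathbb F_{11}^\times\otimes\mathbb Z_5|=5$. The Euler characteristic formula gives $H^1(\mathcal O_k[1/55],\mathbb Z_5(2))=0$.

Now use Shapiro's lemma and the sequence
$$0\to\mathcal O(\theta)\to\mathbb Z_5[\mathrm{Gal}(L/\mathbb Q)]\to\mathbb Z_5\to0.$$
They show that $|Q|$ is the $5$-part of
$$\zeta_L(-1)/\zeta_{\mathbb Q}(-1)=N_{\mathbb Q(\zeta)/\mathbb Q}(-B_{2,\theta}/2).$$
By Lemma 3.5.1, $Q$ has length $2$ over $\mathcal O$. It is thus killed by $5$, and $Q/5Q$ has length $2$. □

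**3.5.3. Corollary.** *Every nonzero $\Lambda(G)$-submodule of $\mathcal X$ has $\Lambda(H)$-rank $4$. Every nonzero $\Omega(G)$-submodule of $\overline{\mathcal X}$ has $\Omega(H)$-rank $4$.*

*Proof.* By Proposition 3.4.2, the polynomial (3.3.1) is
$$U^2(U-r_3s^2)(U+r_3s^2)-y^4.$$
Since $r_3\ne0$, it is an Eisenstein polynomial in $y$ for the prime $U-r_3s^2$. It is therefore irreducible in $R[U]$. Being monic in $U$, it is irreducible over $\operatorname{Frac}R$. Apply Proposition 1.2.2. □

## 4. Consequences

**4.1. The Selmer module.**

**4.1.1. Theorem.** *Let $E=X_1(11)$, $F_\infty=\mathbb Q(E[5^\infty])$ and $G=\mathrm{Gal}(F_\infty/\mathbb Q(\mu_5))$. Let $X$ be the dual of the $5^\infty$-Selmer group of $E$ over $F_\infty$.*

*(1) The module $X$ is not pseudo-null, but its quotient by any nonzero $\Lambda(G)$-submodule is pseudo-null. Thus $X$ is simple modulo pseudo-null modules.*

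*(2) The module $X$ is torsion-free over $\Lambda(C)$ and completely faithful over $\Lambda(G)$.*

*Proof.* Assertion (1) follows from Proposition 3.2.3, Corollary 3.5.3 and the first fact of §1.1.

Suppose that a nonzero $f\in\Lambda(C)$ has a nonzero kernel on $\mathcal X$. This kernel is a $\Lambda(G)$-submodule, so it has rank $4$. Then $f\mathcal X$ is a torsion submodule of a free $\Lambda(H)$-module, and $f\mathcal X=0$.

We may divide $f$ by a power of $5$ so that its reduction is a unit times $(z-1)^k$. Then $(\overline A-I)^k=0$. But $\overline A-I\equiv sI\bmod J_2$, so the class of this power in degree $k$ is $s^kI\ne0$. This contradiction shows that $X$ is $\Lambda(C)$-torsion-free.

Finally, $X$ is finitely generated and torsion-free over $\Lambda(H)$. So it is a torsion $\Lambda(G)$-module without nonzero pseudo-null submodules, and Ardakov's criterion applies. □

**4.1.2. Corollary.** *Either the $5$-primary Tate–Shafarevich group of $E$ over $F_\infty$ is zero, or the dual of $E(F_\infty)\otimes\mathbb Q_5/\mathbb Z_5$ is pseudo-null.*

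*Proof.* The dual of the first group is a submodule of $X$, and the quotient is the dual of the second. □

**4.2. The fine Selmer module.**

**4.2.1. Theorem.** *For $E=X_1(11)$, the dual fine Selmer group over $F_\infty=\mathbb Q(E[5^\infty])$ is pseudo-null. So is the Galois group of the maximal unramified abelian pro-$5$ extension of $F_\infty$.*

*Proof.* We have an exact sequence
$$\overline{\mathcal X}\to H^2(\mathcal G,T\otimes\Omega(G))\to H^2(F_{\mathfrak p},T^-\otimes\Omega(G)).$$
By local duality the last term is $\Omega(G)\otimes_{\Omega(G_{\mathfrak p})}\mathbb F_5$, which is finitely generated and torsion over $\Omega(H)$. By (2.3.1), the middle term is an extension of $N$ by $N$. In particular $N$ is finitely generated over $\Omega(H)$.

Tensor with the skew field of fractions $\mathcal D$ of $\Omega(H)$. By Corollary 3.5.3, $\mathcal D\otimes\overline{\mathcal X}$ is a simple $\mathcal D[z]$-module. It surjects onto an extension of $\mathcal D\otimes N$ by itself, so $\mathcal D\otimes N=0$. By Lemma 2.3.1, $Y$ and $X'$ are pseudo-null.

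The completions of $F_\infty$ above $5$ contain the unramified $\mathbb Z_5$-extension of $\mathbb Q_5$, because the character on $T^-$ has infinite order. Hence $X'$ is the whole unramified module. □

## 5. The Hesse pencil

For pseudo-nullity alone, the linear term can be enough. This allows the curve to vary.

**5.1. The curves.** Let $p=3$, let $\rho$ be a primitive cube root of unity, and put $F=\mathbb Q(\rho)$ and $\mathfrak p=(1-\rho)$. For $\alpha,\beta\in\mathbb Z[\rho]$, put
$$q_1=\beta,\qquad q_2=\beta-\alpha,\qquad q_3=\beta-\rho^2\alpha,\qquad q_4=\beta-\rho\alpha.$$
We make the hypothesis

(Pr) $\qquad\alpha\equiv-3$ and $\beta\equiv4\pmod9$, and $q_1,\dots,q_4$ are prime elements.

Then
$$q_1\equiv1+3,\quad q_2\equiv1-3,\quad q_3\equiv1-3\rho,\quad q_4\equiv1-3\rho^2\pmod 9.\tag{5.1.1}$$
So the four primes $v_i=(q_i)$ are distinct, $\alpha$ and $\beta$ are coprime, and $Nv_i\not\equiv1\bmod9$.

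We use a theorem of Kai [14, Theorem 1.1]. Take finitely many polynomials of degree one over a ring of integers, with pairwise independent linear parts, whose product has no fixed prime divisor. Then their values are simultaneously prime infinitely often.

This applies to the $q_i$ with $\alpha=-3+9t_1$ and $\beta=4+9t_2$. Indeed, they are units at $\mathfrak p$, and modulo any other prime we can take $\alpha\equiv0$ and $\beta\equiv1$. Hence infinitely many pairs satisfy (Pr).

For such a pair, let $E=E_0$ be the cubic
$$\beta(X_0^3+X_1^3+X_2^3)=3\alpha X_0X_1X_2,\qquad j(E)=\frac{27\alpha^3(\alpha^3+8\beta^3)^3}{\beta^3(\alpha^3-\beta^3)^3},$$
with a flex as origin. Its nine flexes form $V=E[3]$ and are rational over $F$. We obtain infinitely many values of $j$. None is integral, so these curves have no complex multiplication.

Here $S=\{\mathfrak p,v_1,\dots,v_4\}$. At the $v_i$, the curve reduces to the four triangles of the Hesse pencil. The reduction is split multiplicative, with $v_i(j)=-3$.

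The line $\ell_i=\ell_{v_i}$ consists of the three flexes on the side of the triangle through the origin. The four triangles give the four classes of parallel lines of the affine plane $V$. So the $\ell_i$ are the four lines of the vector space $V$. Lemma 2.1.1 applies to each $v_i$, and $\mathrm{Gal}(F_\infty/F)=G$.

**5.2. Pseudo-nullity.**

**5.2.1. Theorem.** *Under (Pr), the modules $Y$ and $X'$ over $F(E[3^\infty])$ are pseudo-null. In particular, Conjecture B holds over the $3$-power division tower for infinitely many curves over $\mathbb Q(\mu_3)$, without complex multiplication and with distinct $j$-invariants.*

*Proof.* Put $k=\overline{\mathbb F}_3$. By §2.2, the module $N=H^2(\mathcal G,\Omega(G))$ is the cokernel of a matrix $D$ such that $D(\xi)$ is, up to sign,
$$\xi\,\cup\ :\ H^1(\mathcal G,k)\to H^2(\mathcal G,k)\cong\bigoplus_{i=1}^4H^2(F_{v_i},k).$$
By Lemma 2.3.1, it suffices to check the hypotheses of Lemma 1.3.1.

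The space $H^1(\mathcal G,\mathbb F_3)$ has the basis $\rho,1-\rho,q_1,\dots,q_4$. Locally,
$$F_{\mathfrak p}^\times\otimes\mathbb F_3=\langle1-\rho\rangle\oplus\langle\rho\rangle\oplus(1+3\mathcal O_{\mathfrak p})/(1+9\mathcal O_{\mathfrak p}).$$
By (5.1.1), the space $K\subset H^1(\mathcal G,k)$ of classes trivial at $\mathfrak p$ therefore has the basis $q_1q_2$, $q_2q_3q_4$. Every nonzero element of $K$ is ramified at two or more of the $v_i$. For each $i$, some element of $K$ is ramified at $v_i$.

Suppose that $D(\xi)$ is not surjective. Then there are $c_i\in k$, not all zero, such that the family $(c_i\xi_{v_i})_i$ is orthogonal to every global class. By Poitou–Tate duality,
$$(c_i\xi_{v_i})_i=(\kappa_{v_i})_i\quad\text{for some }\kappa\in K.\tag{5.2.1}$$
The class $\tau$ is unramified and nonzero at each $v_i$. For $\xi=\tau$, relation (5.2.1) would force $\kappa=0$, and then all $c_i=0$. So $D(\tau)$ is surjective.

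Now identify $\mathrm{Hom}(G,k)$ with $\mathrm{End}(V\otimes k)$ by the trace form, and choose generators $l_i$ of $\ell_i$. By Lemma 2.1.1, the rule $\xi_{v_i}\mapsto\xi(l_i)$ identifies $H^1(F_{v_i},k)$ with $V\otimes k$. Since $\tau$ corresponds to the identity, the unramified line corresponds to $kl_i$. Localization thus gives four nonzero linear maps
$$f_i:K\to V\otimes k,$$
defined over $\mathbb F_3$.

We claim that the functions $f_i(\kappa)\wedge f_j(\kappa)$ do not all vanish identically on $K$. Suppose that they do. There are two cases.

- If one $f_i$ is invertible, the others are nonzero scalar multiples of it. The class $q_1q_2$ is unramified at $v_3$ and $v_4$, so it gives a nonzero vector in $kl_3\cap kl_4$. This is impossible.
- Otherwise, all the $f_i$ have rank one and the same image. This line is defined over $\mathbb F_3$, so it is some $kl_i$. Then all of $K$ is unramified at $v_i$, which is false.

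This proves the claim. Consider now the closed set
$$Z=\{([\kappa],\xi)\in\mathbb P(K)\times\mathrm{End}(V\otimes k):\ \xi(l_i)\wedge f_i(\kappa)=0\ \text{ for all }i\}.$$
For every $[\kappa]$, at least two of the $f_i(\kappa)$ are nonzero, so the fibre of $Z$ has dimension at most $2$. For all but finitely many $[\kappa]$, the four vectors $f_i(\kappa)$ are nonzero and not all proportional. Then $\xi$ must send three distinct lines into three given lines that are not all equal, and the fibre has dimension at most $1$. Since $\mathbb P(K)$ is a line, $\dim Z\le2$.

By (5.2.1), if $D(\xi)$ is not surjective, then either $\xi$ lies in the projection of $Z$, or $\xi(l_i)=0$ for some $i$. These sets have dimension at most $2$, as required. □
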